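\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\tT}{\widetilde{\mathbb{T}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\mathrm{Ad}\,}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\square$\vspace{3mm}}

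\begin{document}

\title{Multiplicity One for Torsion Classes and the Size of Deformation Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field, $k$ a finite field of characteristic $p$, and
$$\rb:G_K\rightarrow GL_2(k)$$
a continuous, absolutely irreducible representation. We want to know how large its deformation ring is.

Over $\Q$, Khare and Ramakrishna [KR] study this question by Galois cohomology. They add auxiliary primes until the deformation ring has a $W(k)$-valued point with finite Selmer group, and they conjecture that the whole ring is a finite flat complete intersection. For odd representations this structure is explained by an isomorphism with a Hecke algebra. Over $K$ the expected dimension is one smaller, and the deformation ring is often a finite ring. What should describe it is the torsion in the homology of a Bianchi manifold (see [CV]).

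Calegari and Geraghty [CG] showed, assuming local-global compatibility, that this homology is {\em free} over the deformation ring. When the class lifts to a cusp form, multiplicity one for automorphic forms shows that the rank is one. For classes that do not lift, their method leaves the rank undetermined, and there is no $q$-expansion principle to fall back on. The same unknown multiplicity appears in [GN]. We prove here that for ordinary classes with large image the rank is one. The homology is then a single copy of the deformation ring, and in particular the two have the same order.

Here is the setting. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $k$. We enlarge $\cO$ when convenient. Let $\ve$ be the cyclotomic character, $c\in G_\Q$ a complex conjugation, and $g^c=cgc$. Our normalisations are those of [ACC]. Put
$$Y_U=GL_2(K)\backslash\bigl(\mathbb{H}^3\times GL_2(\mathbb{A}_K^\infty)/U\bigr),$$
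and write $Y_0(\n)$ when $U=U_0(\n)$. Fix a squarefree ideal $\n$ prime to $p$. Let $S$ consist of $p$ and the rational primes that ramify in $K$ or lie under $\n$.

Suppose that $p$ splits in $K$. A {\em weight} $h$ consists of integers $h_{v,1}<h_{v,2}$ for each $v|p$. Let $V_h$ be the local system of $\cO$-modules whose eigenforms have these Hodge--Tate weights. The Hecke operators at $v$ on the ordinary part $H^2(Y_0(\n p),V_h)^{ord}$ define characters $\phi_{v,1},\phi_{v,2}$ of $G_v$, with $\phi_{v,i}=\ve^{-h_{v,i}}$ on inertia ([ACC], Section 5). For constant coefficients the weight is $(0,1)$, and $\phi_{v,1}$ and $\ve\phi_{v,1}\phi_{v,2}$ are the unramified characters taking Frobenius to $U_v$ and $S_v$.

Let $\T$ be the algebra generated by all the operators $T_v,S_v,U_v$ on this ordinary part. Let $\m$ be a maximal ideal of $\T$, and $\rb$ the representation attached to it by Scholze [S]. For $v\nmid\n p$ let $\alpha_v,\beta_v$ be the roots of $X^2-T_vX+q_vS_v$ modulo $\m$. For $v|\n$ let them be $U_v$ and $q_vS_v/U_v$ modulo $\m$. We make the following hypotheses.
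\begin{itemize}
\item[(i)] $p\geq7$, and $p$ splits in $K$.
\item[(ii)] The image of $\rb\times\rb^c$ contains a conjugate of $SL_2(\F_p)\times SL_2(\F_p)$.
\item[(iii)] For $v|p$, the ratio $\overline\phi_{v,1}/\overline\phi_{v,2}$ is neither $1$ nor $\overline\ve$.
\item[(iv)] For $v\nmid p$ above $S$, we have $q_v\not\equiv\pm1$ mod $p$, $\alpha_v\neq\beta_v$, and $H^0(G_v,\ad\rb(1))=0$. If moreover $v\nmid\n$, then $\alpha_v/\beta_v\neq q_v^{\pm1}$.
\end{itemize}
Hypothesis (iv) is a form of minimality of the level.

\begin{definition}\label{ring}
A lift of $\rb$ is {\em ordinary of weight $h$} if for each $v|p$ its restriction to $G_v$ is conjugate to
$$\begin{pmatrix}\phi_1&*\\0&\phi_2\end{pmatrix},$$
where $\phi_i$ lifts $\overline\phi_{v,i}$ and equals $\ve^{-h_{v,i}}$ on inertia. We write $R$ for the universal ring of deformations of $\rb$ that are ordinary of weight $h$ and unramified outside $S$. The determinant is not fixed.
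\end{definition}

We shall see in Proposition \ref{gma} that $\rb$ itself has this form, so that $R$ is defined. Our main result is the following.

\begin{theorem}\label{main}
Assume (i)--(iv). Then $R\simeq\T_\m$, and $H^2(Y_0(\n p),V_h)^{ord}_\m$ is free of rank one over $R$.
\end{theorem}

With constant coefficients this describes the abelianisations of the congruence subgroups of level $\n$.

\begin{cor}\label{constant}
Let $\m$ be a maximal ideal of the Hecke algebra of $H_1(Y_0(\n),\cO)$ satisfying (i), (ii) and (iv). Suppose that $T_v(T_v^2-S_v)\notin\m$ for $v|p$. Then
$$H_1(Y_0(\n),\cO)_\m\simeq R.$$
In particular $H_1(Y_0(\n),k)/\m$ is one dimensional. If $\m$ does not come from a cusp form, then $R$ is a finite complete intersection ring of order $\#H_1(Y_0(\n),\cO)_\m$.
\end{cor}

\noindent{\bf Remarks:}
\newline\noindent
$1$) What is new is the rank. Freeness comes from the method of [CG], and the local-global compatibility that it needs comes from the method of [ACC].
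\newline\noindent
$2$) We use Mok's multiplicity formula [Mok] for the group $U(2,2)$. Our results therefore depend on the same inputs as his, among them the twisted weighted fundamental lemma.
\newline\noindent
$3$) We do not prove that a given $\rb$ occurs in homology. Nor do we prove the conjecture of [KR] for even representations of $G_\Q$.
\vspace{3mm}

The proof goes as follows. After a twist and a change of weight, {\em two} copies of the Bianchi module occur in the boundary cohomology of $U(2,2)$ in the middle degree. They are thus a quotient of a lattice of cusp forms, where multiplicities are known. The Galois action on the Shimura variety shows that they are a quotient of a part of the lattice which has rank {\em two} over its Hecke algebra.

This alone bounds nothing, since a module of rank two over a singular ring may need many generators. The singularities of the Hecke algebra along its Eisenstein locus are controlled by two Selmer groups of Asai type. We choose auxiliary primes, using Chebotarev's theorem in Heisenberg extensions, so that after patching both Selmer groups have generic rank at most one. The patched Hecke algebra then becomes a discrete valuation ring at its Eisenstein prime, and the bound follows.

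The use of the boundary of unitary Shimura varieties follows [S] and [ACC]. We use the language of reducibility ideals of [BC1]; the relation between these Eisenstein congruences and Asai Selmer groups appears in Berger's work [Be]. The bilinear forms of Section 5 are analogues of the tame height pairings of Mazur and Tate [MT].

\section{Auxiliary sets}

By (i) there are split primes $\ell$ with $p\nmid\#GL_4(\F_\ell)$. Every level that we use therefore has a neat normal subgroup of index prime to $p$, and we say no more about neatness. By (ii), Dickson's classification and Goursat's lemma, the derived group of the image of $\rb\times\rb^c$ is $SL_2(k_1)\times SL_2(k_1)$ for some finite field $k_1$. This group is perfect.

\begin{fact}[{[S], [CGH]}]\label{galois}
Let $U$ be maximal outside a finite set $S_1\supset S$ of rational primes. Consider the algebra generated by the $T_v$ and $S_v$, for $v$ not above $S_1$, on $H^*(Y_U,V_h)$. To each maximal ideal is attached a semisimple representation of $G_{K,S_1}$ in which $\mathrm{Frob}_v$ has characteristic polynomial $X^2-T_vX+q_vS_v$. If it is absolutely irreducible, it lifts to a representation over the localised algebra with the same property.
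\end{fact}

The absence of a nilpotent ideal here is the theorem of [CGH], which applies because $p$ splits. We also need the usual stabilisation.

\begin{lemma}\label{stab}
Suppose that $U$ is maximal at $v$ and that $p\nmid q_v+1$. If $v|p$, take constant coefficients. Suppose that the Hecke polynomial at $v$ has distinct roots $\alpha\neq0$ and $\beta$ modulo $\m$, and that $T_v^2-(1+q_v)^2S_v\notin\m$. Then passing to Iwahori level at $v$ and localising at $U_v\equiv\alpha$ does not change the cohomology at $\m$.
\end{lemma}

\pf The Iwahori--Hecke algebra has generators $s,w$ with $(s-q_v)(s+1)=0$, $w^2=S_v$ and $U_v=sw$. The idempotent $e=(1+s)/(1+q_v)$ projects to level $U$. There is a central element $Z$ with $U_v^2-ZU_v+q_vS_v=0$, and it acts as $T_v$ on the image of $e$. We have
$$ew(1-e)we=\bigl(S_v-Z^2/(1+q_v)^2\bigr)e,$$
and the same identity with $e$ and $1-e$ exchanged. After completing the centre at our eigenvalues, the algebra is therefore a ring of $2\times2$ matrices. Both $e$ and the projector to $U_v\equiv\alpha$ are idempotents of rank one, so they are conjugate.\eop

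We may thus assume that every prime above $S\setminus\{p\}$ divides $\n$.

Next we choose a twist. Let $L_0$ be the extension of $K$ cut out by $\rb$, $\rb^c$ and $\overline\ve$.

\begin{lemma}\label{twist}
After adding one prime to $S$, in a way that preserves the hypotheses, the ring $R$ and the localised cohomology, we can find a prime $t$ and a character $\chi:G_{\Q,S}\to\cO^\times$ of order $t$ such that
\newline\noindent
1) $t$ is prime to $p(p^2-1)[L_0:\Q]$ and to the orders of the $\overline\phi_{v,i}$ and of the $\alpha_v,\beta_v$ for $v|\n$;
\newline\noindent
2) $\chi$ is tamely ramified, unramified at $p$, and nontrivial on $G_\ell$ for every $\ell\in S$.
\end{lemma}

\pf The trace takes at least $p$ values on each coset of $SL_2(\F_p)$ in $GL_2(k)$. By (ii) there is therefore $g\in G_K$ such that $\overline\ve(g)\neq\pm1$, and neither $\rb(g)$ nor $\rb^c(g)$ has eigenvalue ratio $1$ or $\overline\ve(g)^{\pm1}$. For large $t$ the field $L_0$ is linearly disjoint from $\Q(\mu_t,\ell^{1/t}:\ell\in S)$. Choose a prime $\ell_1\equiv1$ mod $t$, with Frobenius $g$ in $L_0$, modulo which no $\ell\in S$ is a $t$th power. Take $\chi$ of order $t$ and conductor $\ell_1$. Lemma \ref{stab} applies at the two primes above $\ell_1$, and every lift of $\rb$ is unramified there.\eop

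By the {\em $t$-part} of a character with values in $\overline k^\times$ we mean its $t$-primary component. For a representation $\rho$ of $G_K$ put
$$\rho'(g)=\ve^{-3}(g)\,{}^{\mathsf T}\!\rho(g^c)^{-1}.$$
Set $\varrho=\rb\otimes\chi$ and $\overline r=\varrho\oplus\varrho'$.

We also change the weight. By Hida's independence of weight ([ACC], Section 5.2), the ordinary cohomology of $V_h/p^m$ depends as a Hecke module only on $h$ modulo $(p-1)p^{m-1}$. The same is true of $R/p^m$. Since $H^2$ is the top nonzero degree, it commutes with reduction modulo $p^m$. It is therefore enough to prove Theorem \ref{main} for a set of weights that meets every congruence class. Write $p=\p\p^c$, identify $G_\p$ with $G_p\subset G_\Q$, and put
$$(h_1,h_2,h_3,h_4)=(h_{\p,1},\ 3-h_{\p^c,2},\ 3-h_{\p^c,1},\ h_{\p,2}).$$
From now on we assume that
\begin{equation}\label{weight}
h_{i+1}-h_i\geq2\quad(i=1,2,3),\qquad h_1+h_4\neq h_2+h_3 .
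\end{equation}
As $h_4-h_1\neq h_3-h_2$, there is no cuspidal cohomology in weight $h$ ([BW]). So the cohomology at $\m$ is finite at every level.

\begin{definition}
An {\em auxiliary set of depth $n\geq1$} is a finite set $Q$ of rational primes $q\notin S$ such that $q$ splits in $K$, $q\equiv1$ mod $p^n$, $\chi(\mathrm{Frob}_q)\neq1$, and $\alpha_v\neq\beta_v$ for both $v|q$.
\end{definition}

For $v|q\in Q$ the four eigenvalues of $\overline r(\mathrm{Frob}_v)$ are distinct, as one sees from their $t$-parts.

Fix $\sigma_0\in G_K$ that acts trivially on $K(\mu_{p^\infty},\ell^{1/p}:\ell\in S)$, has $\chi(\sigma_0)\neq1$, and has distinct eigenvalues in each of $\rb$ and $\rb^c$. It exists because $SL_2(k_1)^2$ is perfect and $t$ is prime to the degrees of the other fields involved. Primes whose Frobenius is close enough to $\sigma_0$ are auxiliary of any given depth.

Let $T$ be the diagonal torus of $G=\mathrm{Res}_{K/\Q}GL_2$. Let $\Delta_Q$ be the largest $p$-quotient of $\prod_{q\in Q}T(\F_q)$. It is a product of $4\#Q$ cyclic groups of order at least $p^n$. Let $\fa_Q$ be the augmentation ideal of $\cO[\Delta_Q]$, and let $U(Q)$ be the kernel of $U_0(\n p\prod q)\to\Delta_Q$.

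Let $\mathcal C_Q$ be the localisation of $R\Gamma(Y_{U(Q)},V_h)^{ord}$ at $\m$ and at $U_v\equiv\alpha_v$ for $v$ above $Q$. Put $N_Q=H^2(\mathcal C_Q)$. The module in Theorem \ref{main} is $N_\emptyset$.

\begin{lemma}\label{square}
We have $N_Q/\fa_Q\simeq N_\emptyset$. Moreover $N_Q$ is the cokernel of an endomorphism of $\cO[\Delta_Q]^a$, where $a=\dim_kN_\emptyset/\varpi$.
\end{lemma}

\pf This is as in [CG]. The complex $\mathcal C_Q$ is perfect over $\cO[\Delta_Q]$, and its derived coinvariants give the complex at Iwahori level. Since $\rb$ is irreducible, the mod $\varpi$ cohomology of the latter lies in degrees $1$ and $2$. A minimal model of $\mathcal C_Q$ thus has two terms, and they have the same rank because the cohomology is finite. Now apply Lemma \ref{stab} at the primes above $Q$.\eop

\section{Eisenstein congruences}

Let $\tG=U(2,2)$ be the quasi-split unitary group for $K/\Q$. Let $P$ be its Siegel parabolic, whose Levi factor is $G$. The locally symmetric spaces $\tX$ of $\tG$ have complex dimension $4$. Identify $\tG(\Q_p)$ with $GL_4(K_\p)$, and let $\tV$ be the local system with Hodge--Tate weights $h_1,\dots,h_4$. Its highest weight is regular by (\ref{weight}). As before, the Hecke operators at $p$ on the ordinary part define characters $\psi_1,\dots,\psi_4$ of $G_p$.

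Put $\phi'_i(g)=\ve^{-3}(g)\phi_{\p^c,3-i}(g^c)^{-1}$. These are the diagonal characters at $\p$ of $\rho'$ when $\rho$ is ordinary.

Fix an auxiliary set $Q$, and let $\Sigma=(S\setminus\{p\})\cup Q$. For $\ell\in\Sigma$ we work at levels between the Iwahori subgroup and its pro-$\ell$ radical. At such levels invariants are computed by the normalised Jacquet module for the Borel subgroup (see [V]). In this way $T(\Q_\ell)$ acts on $H^*(\mathcal C_Q)$ with a single residual character $\xi_\ell$, given by the $\alpha_v$ and $\beta_v$. Put
$$\widetilde\xi_\ell=\xi_\ell\cdot(\chi\circ\det)\cdot\delta_P^{-1/2}.$$
Its $t$-part is $\chi\circ\det$.

In coordinates this $t$-part is $(\chi,\chi,\chi^{-1},\chi^{-1})$ if $\ell$ splits, and the Weyl group $\widetilde\Omega$ of $\tG(\Q_\ell)$ permutes the entries. If $\ell$ does not split it is $(\chi,\chi)$, and $\widetilde\Omega$ permutes and inverts the entries. Let $\Omega$ be the Weyl group of $G(\Q_\ell)$. In both cases we see:
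\begin{quote}
$(*)$ If $w\in\widetilde\Omega$ and $w(\chi\circ\det)$ agrees with $\chi\circ\det$ on the centre of $G(\Q_\ell)$, then $w\in\Omega$.
\end{quote}
Since $\alpha_v\neq\beta_v$, it follows that $\widetilde\xi_\ell$ has trivial stabiliser in $\widetilde\Omega$.

We give $\tX$ hyperspecial level outside $S\cup Q$ and Iwahori level at $p$. At $\ell\in\Sigma$ we take the elements of the Iwahori subgroup whose diagonal part is trivial in $\Delta_Q$ and is killed by $\chi\circ\det$. This subgroup has pro-order prime to $p$. The subscript $loc$ will denote the ordinary part, localised at
\begin{itemize}
\item the maximal ideal $\widetilde\m$ of the spherical Hecke algebra corresponding to $\overline r$,
\item the characters $\widetilde\xi_\ell$ for $\ell\in\Sigma$,
\item $(\overline\psi_1,\dots,\overline\psi_4)=(\chi\overline\phi_{\p,1},\ \chi^{-1}\overline\phi'_1,\ \chi^{-1}\overline\phi'_2,\ \chi\overline\phi_{\p,2})$.
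\end{itemize}

\begin{fact}[{[CS], [Ko]; see also [CN], Section 2.1}]\label{vanish}
Suppose there is a split prime $q$, outside the level, such that for $v|q$ no two eigenvalues of $\overline r(\mathrm{Frob}_v)$ have ratio $q$. Then $H^i(\tX,\tV/\varpi)_{\widetilde\m}=0$ for $i<4$, and $H^i_c(\tX,\tV/\varpi)_{\widetilde\m}=0$ for $i>4$.
\end{fact}

Any auxiliary prime outside $Q$ satisfies this hypothesis. Let $\tX^P$ be the stratum of the Borel--Serre boundary $\partial\tX$ attached to $P$.

\begin{fact}[{[ACC], Sections 2.4, 5.3 and 5.4}]\label{boundary}
At $\widetilde\m$, restriction from $\partial\tX$ to $\tX^P$ is an isomorphism on cohomology. In the limit over levels at $\Sigma$, the complex $R\Gamma(\tX^P,\tV/\varpi^m)^{ord}$ has a filtration with graded pieces
$$\mathrm{Ind}_{P(\Q_\Sigma)}^{\tG(\Q_\Sigma)}R\Gamma(Y,V_J/\varpi^m)^{ord}[-l(J)],$$
indexed by the two element subsets $J\subset\{1,2,3,4\}$. On this piece $(\psi_i)_{i\in J}=(\phi_{\p,1},\phi_{\p,2})$ and $(\psi_i)_{i\notin J}=(\phi_1',\phi_2')$, which determines the weight of $V_J$. The spherical Hecke algebra acts through the Satake map $\rho\mapsto\rho\oplus\rho'$. Finally $l(\{1,4\})=l(\{2,3\})=2$.
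\end{fact}

Put $H_Q=H^4(\tX,\tV)_{loc}$. We let the Hecke operators of $\tG$ act on $N_Q$ through the twist by $\chi$ and the Satake map.

\begin{prop}\label{onto}
$H_Q$ is free over $\cO[\Delta_Q]$, and $H_Q[1/p]=H^4_c(\tX,\tV)_{loc}[1/p]$. Restriction to $\tX^P$ gives a surjection $H_Q\to N_Q\oplus N_Q$, equivariant for $\Delta_Q$ and for the spherical Hecke algebra.
\end{prop}

\pf We first compute the boundary cohomology. An eigensystem of $G$ that contributes at $\widetilde\m$ has Galois representation $\varrho$ or $\varrho'$. Its central character therefore has $t$-part $\chi^2$ or $\chi^{-2}$. The central Hecke operators of $G$ outside $S\cup Q$ act on $R\Gamma(\tX^P,\tV)_{loc}$, and they split it into two summands accordingly.

Take the first summand. Up to $\overline\ve$, the product $\prod_{i\in J}\overline\psi_i$ is the central character at $\p$. Its $t$-part is $\chi^2$ only for $J=\{1,4\}$, so only this graded piece survives, and $V_J=V_h$. At $\ell\in\Sigma$, the Jacquet module of an induced representation is filtered by Weyl conjugates of the Jacquet module of the inducing representation, one for each coset of $\Omega$ in $\widetilde\Omega$ ([V]). By $(*)$ only the trivial coset survives localisation. What is left is the twist by $\chi\circ\det$ of $H^{*-2}(\mathcal C_Q)$.

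In the second summand, by the same argument, only $J=\{2,3\}$ survives, together with the coset that inverts $\chi\circ\det$. The nontrivial element of $N_{\tG}(G)/G$ acts on $G$, up to an inner automorphism, by $g\mapsto g^c/\det g^c$. Apply this automorphism and twist by the modulus character of $P$. This identifies the cohomology of $Y$ at $\varrho$ with that at $\varrho'$, and exchanges $(\phi_{\p,i})$ with $(\phi_i')$. The two induced representations have the same Satake parameters, and their Jacquet modules have the same graded pieces. So the second summand is another copy of $H^{*-2}(\mathcal C_Q)$.

The same computation applies modulo $\varpi$, and shows that $H^i(\partial\tX,\tV/\varpi)_{loc}=0$ unless $i=3,4$. By Fact \ref{vanish}, $H^i(\tX,\tV/\varpi)_{loc}$ then vanishes for $i\neq4$. A perfect complex over $k[\Delta_Q]$ with only one cohomology group has that group free. Hence $H_Q$ is free over $\cO[\Delta_Q]$. It surjects onto the boundary cohomology because $H^5_c(\tX,\tV)_{loc}=0$. The boundary cohomology is finite, which gives the remaining assertion.\eop

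It follows that $H_Q[1/p]$ is a semisimple Hecke module, computed by the discrete spectrum. We recall what is known about the representations that occur.

\begin{fact}\label{aut}
Let $\pi$ be a discrete automorphic representation of $\tG$, cohomological for $\tV$.
\newline\noindent
1) {\rm([Mok])} The base change of $\pi$ is a sum $\Pi_1\boxplus\dots\boxplus\Pi_s$ of conjugate self-dual cuspidal representations. If $s=1$, the representations with this base change are those whose components lie in the local packets, and each has multiplicity one. The packet at infinity consists of six discrete series, each contributing one dimension to $H^4$. The packet at $\ell$ has at most one member unramified for a given hyperspecial subgroup. It is a singleton if $\ell$ splits, or if no irreducible summand of the local parameter is conjugate self-dual.
\newline\noindent
2) {\rm([BGGT], Theorem 2.1.1; [BC2])} There is a semisimple representation $r_\pi=\oplus r_i$ of $G_K$, with $r_i'\simeq r_i$, that is pure of weight $3$ and compatible with the local Langlands correspondence away from $p$. It carries a nondegenerate symmetric form with
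$$\langle r_\pi(g)u,r_\pi(g^c)u'\rangle=\ve^{-3}(g)\langle u,u'\rangle.$$
3) {\rm([Ge])} The ordinary subspace of $\pi_p$ has dimension at most one. If it is nonzero, $r_\pi|_{G_p}$ is upper triangular with diagonal $\psi_1,\dots,\psi_4$.
\end{fact}

The tower $\tX$ is a union of components of the Shimura tower of $GU(2,2)$, defined over $K^{ab}$. So $G_{K^{ab}}$ acts on $H_Q$, commuting with the Hecke operators.

\begin{fact}\label{action}
1) {\rm([Mo], Section 7.3)} If $s=1$, every irreducible $G_{K^{ab}}$-constituent of the $\pi^\infty$-part of the cohomology is a constituent of $\Lambda^2r_\pi$.
\newline\noindent
2) {\rm([P])} The group $H^4(\tX^P,\tV/\varpi^m)$ is the sum of the stalks of $R^4j_*(\tV/\varpi^m)$ at the zero dimensional cusps, where $j$ is the inclusion in the minimal compactification. The Galois action on these stalks comes from the reciprocity law of a torus, so $G_{K^{ab}}$ acts trivially.
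\end{fact}

Let $\tT_Q$ be the $\cO$-algebra generated by the spherical Hecke operators at split primes acting on $H_Q$. It is reduced and finite flat over $\cO$.

By (ii) there is $\gamma\in G_{K^{ab}}$ with $\rb(\gamma)=1$ and $\rb(\gamma^c)=-1$. Let $M_Q$ be the largest direct summand of $H_Q$ on which $\gamma-1$ is topologically nilpotent.

\begin{prop}\label{two}
$M_Q$ is free over $\cO[\Delta_Q]$ and surjects onto $N_Q\oplus N_Q$. The module $M_Q/\fa_Q$ is a module over $\tT_\emptyset$, and each characteristic zero eigensystem occurs in it with multiplicity at most two.
\end{prop}

\pf The first sentence follows from Proposition \ref{onto} and Fact \ref{action}(2).

Let $\pi$ contribute to $H_Q$. No proper summand of $\overline r$ is preserved by $\rho\mapsto\rho'$, so $s=1$. At a nonsplit $\ell\in S$, the local parameter is a sum of two parts whose residual constituents have $t$-parts $\chi$ and $\chi^{-1}$. Conjugate duality exchanges the two parts, so the packet is a singleton. Thus $\pi^\infty$ is determined by the eigensystem of $\tT_Q$. For $\ell\in\Sigma$, the character $\widetilde\xi_\ell$ has trivial stabiliser, so the part of the Jacquet module of $\pi_\ell$ lifting it has dimension at most one. By Fact \ref{aut} the eigenspace has dimension six.

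We claim that the Zariski closure of the image of $r=r_\pi$ contains $SL_4$.

If $r$ were reducible, it would be $\rho\oplus\rho'$ with $\rho$ lifting $\varrho$. Then $\rho$ has Hodge--Tate weights $h_1,h_4$ at $\p$ and $3-h_3,3-h_2$ at $\p^c$. Since $\det\rho$ is pure of weight $6$, this gives $h_1+h_4=h_2+h_3$, contrary to (\ref{weight}).

Next, $r$ is not induced. Indeed the Galois closure of the inducing field would be solvable over $K$. Over it $\varrho$ and $\varrho'$ remain irreducible and distinct, and each is preserved by $G_K$-conjugation, so they cannot be permuted transitively.

As the Hodge--Tate weights are distinct, $r$ is therefore irreducible on every open subgroup. The derived Lie algebra of its image is $\mathfrak{sl}_4$, $\mathfrak{sp}_4$, $\mathfrak{so}_4$ or $\mathfrak{sl}_2$. In the last three cases $r$ is self-dual up to twist. By (ii) this forces $\det\varrho=\det\varrho'$, which is false on $t$-parts. The claim follows.

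Hence $\Lambda^2r$ is irreducible on $G_{K^{ab}}$, and by Fact \ref{action}(1) it is isomorphic to the eigenspace. The residual eigenvalues of $\gamma$ on it are $1,1,-1,-1,-1,-1$. So each eigensystem has multiplicity two in $M_Q$.

Finally suppose that $\Delta_Q$ acts trivially on the eigenspace. For $q\in Q$, the representation $\pi_q$ then has an unramified exponent with residually distinct entries. Since $q\equiv1$ mod $p$, it is an irreducible unramified principal series. So $\pi$ contributes to $H_\emptyset$. By Chebotarev's theorem, omitting the operators at $Q$ does not change $\tT_\emptyset$. As $M_Q/\fa_Q$ is torsion free, the proposition follows.\eop

\section{Selmer groups}

Let $R_Q$ be defined like $R$, with ramification allowed above $Q$. At $v|q\in Q$ every deformation is a sum of two characters. Their restrictions to inertia make $R_Q$ an $\cO[\Delta_Q]$-algebra, and $R_Q/\fa_Q=R$ (see [DDT]).

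Let $A$ be $k$ or $k[x]/(x^2)$, and let $\rho_A$ be an $A$-valued point of $R_Q$. Put $\varrho_A=\rho_A\otimes\chi$ and
$$W_{1,A}=\Hom(\varrho_A',\varrho_A),\qquad W_{2,A}=\Hom(\varrho_A,\varrho_A').$$
These are spaces of $2\times2$ matrices. We extend the action of $G_K$ to $G_\Q$ by letting $c$ act as $X\mapsto-{}^{\mathsf T}\!X$.

On $G_p$, the representation $\varrho_A$ has a subcharacter $\psi_1$ and a quotient $\psi_4$. They define submodules of rank two,
$$W_{1,A}^+=\Hom(\varrho_A',\psi_1),\qquad W_{2,A}^+=\Hom(\psi_4,\varrho_A').$$

\begin{definition}
$\Sel(W_{i,A})$ is the group of classes in $H^1(G_{\Q,S\cup Q},W_{i,A})$ whose restriction to $G_p$ comes from $H^1(G_p,W^+_{i,A})$. We omit $A$ when $A=k$. We write $\Sel(W_i^*)$ for the dual Selmer group, where $W_i^*=\Hom(W_i,k(1))$.
\end{definition}

For $\ell\in S\cup Q$, the $t$-parts show that every $G_\ell$-subquotient of $W_i$ has $H^0=H^2=0$. For $\ell\neq p$ all the local cohomology therefore vanishes. In particular $\Sel(W_i)$ and $\Sel(W_i^*)$ do not depend on $Q$. The local condition at $p$ has dimension $2$, and the invariants of $c$ have dimension $1$. Wiles' formula ([W], Proposition 1.6) gives
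\begin{equation}\label{euler}
\dim\Sel(W_i)=\dim\Sel(W_i^*)+1.
\end{equation}

\begin{prop}\label{gma}
The representation $\rb$ is ordinary of weight $h$. There are finite $\tT_Q$-modules $B_1,B_2$, an ideal $I$, and a surjection $B_1\otimes B_2\to I$, with the following properties.
\newline\noindent
1) $\cO[\Delta_Q]$ acts on $H_Q$ through $\tT_Q$, and there is a surjection $R_Q\to\tT_Q/I$ of $\cO[\Delta_Q]$-algebras.
\newline\noindent
2) $I$ annihilates $N_Q$, and the resulting action of $R_Q$ is the one given by Fact \ref{galois}.
\newline\noindent
3) For each $\tT_Q/I\to A$ there is a map $\Hom_{\tT_Q}(B_i,A)\to\Sel(W_{i,A})$. It is compatible with $A\to k$, and is injective when $A=k$.
\end{prop}

\pf Let $r$ be the product of the $r_\pi$, and let $\mathcal R$ be the $\tT_Q$-algebra generated by $r(G_K)$. The characteristic polynomials of $r$ have coefficients in $\tT_Q$. The adjoint for the symmetric form is $r(g)^\dagger=\ve^{-3}(g)r(g^c)^{-1}$, so it preserves $\mathcal R$.

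The element $u=r(\gamma)-r(\gamma)^\dagger$ satisfies $u^\dagger=-u$. It acts as $2$ on $\varrho$ and as $-2$ on $\varrho'$. Its spectral idempotent $e$ for the residual eigenvalue $2$ therefore has $e^\dagger=1-e$. Choose a basis of the image of $e$ adapted to matrix units in $e\mathcal Re$, and the dual basis of the image of $1-e$. By [BC1], Theorem 1.4.4, we get
$$\mathcal R=\begin{pmatrix}M_2(\tT_Q)&M_2(B_1)\\M_2(B_2)&M_2(\tT_Q)\end{pmatrix},\qquad
\begin{pmatrix}X_1&X_2\\X_3&X_4\end{pmatrix}^\dagger=
\begin{pmatrix}{}^{\mathsf T}\!X_4&{}^{\mathsf T}\!X_2\\{}^{\mathsf T}\!X_3&{}^{\mathsf T}\!X_1\end{pmatrix}.$$
Put $I=B_1B_2$. Modulo $I$ the diagonal blocks are representations $\rho\otimes\chi$ and $(\rho\otimes\chi)'$, where $\rho$ lifts $\rb$.

By (iii) and the $t$-parts, some element of $G_p$ has four distinct values under the $\overline\psi_i$. Let $e_1,\dots,e_4\in\mathcal R$ be its spectral idempotents. For $g\in G_p$, Fact \ref{aut}(3) gives $e_ir(g)e_j=0$ for $i>j$, and $e_ir(g)e_i=\psi_i(g)e_i$ with $\psi_i(g)\in\tT_Q$. So every $\mathcal R$-module $E$ has a $G_p$-stable filtration $F_j=(e_1+\dots+e_j)E$, and $G_p$ acts on $F_j/F_{j-1}$ by $\psi_j$.

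By the $t$-parts, $e_1$ and $e_4$ belong to the first diagonal block, and $e_2$ and $e_3$ to the second. Hence $\rho$ is ordinary of weight $h$ at $\p$ and at $\p^c$, and so is $\rb$. We obtain $R_Q\to\tT_Q/I$. It is surjective because $\tT_Q$ is generated by the coefficients of the characteristic polynomials of $r$.

At $q\in Q$, the same use of idempotents writes $r|_{G_q}$ as a sum of four characters valued in $\tT_Q$. By local-global compatibility, their restrictions to inertia give the action of $\Delta_Q$. This proves 1).

By Fact \ref{galois}, the trace of $r$ acts on $N_Q$ as the sum of the traces of two representations lifting $\varrho$ and $\varrho'$. By [BC1], Proposition 1.5.1, $I$ is the smallest ideal modulo which such a decomposition exists, and the decomposition is unique. This proves 2).

Given $f:B_1\to A$, apply $f$ to the upper right block and discard the lower left block. This defines an $\mathcal R$-module $E_f$ that is an extension of $\varrho_A'$ by $\varrho_A$. Let $b$ be its cocycle. The formula for $\dagger$ gives $b(g^c)=-{}^{\mathsf T}b(g)$, so $b$ extends to $G_\Q$ with $b(c)=0$. The submodule $F_3$ surjects onto $\varrho'_A$ and meets $\varrho_A$ in $\psi_1$. So $b|_{G_p}$ comes from $W_{1,A}^+$. If $A=k$ and $f\neq0$, then some element of the radical of $\mathcal R$ acts nontrivially on $E_f$. The extension is then nonsplit.

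The argument for $B_2$ is the same. There $F_1$ splits the extension over $\psi_1$, which is the required local condition.\eop

\section{Nondegenerate auxiliary sets}

The groups $\Sel(W_i)$ may be large, and auxiliary primes do not change them. Such primes do, however, provide new twists of $\rb$. We shall arrange that most Selmer classes fail to deform along one of these twists.

\begin{definition}\label{nondeg}
An auxiliary set $Q$ is {\em nondegenerate} if
\newline\noindent
1) $R_Q$ is topologically generated over $\cO$ by $4\#Q-1$ elements;
\newline\noindent
2) for each $i=1,2$ there is a map $R_Q\to A=k[x]/(x^2)$ such that the image of $\Sel(W_{i,A})\to\Sel(W_i)$ has dimension at most one.
\end{definition}

\begin{theorem}\label{exist}
There is an integer $s$ such that for every $n$ there is a nondegenerate auxiliary set of depth $n$ and cardinality $s$.
\end{theorem}

Let $W$ be $W_1$ or $W_2$, and put $j=\dim\Sel(W^*)$. We may assume that $\#k>j$. Represent the classes $b\in\Sel(W)$ and $b^*\in\Sel(W^*)$ by cocycles on $G_{\Q,S}$, linearly in the class.

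The class of $b\cup b^*$ in $H^2(G_{\Q,S},k(1))$ is locally trivial. It is therefore zero, since $\mathbb Z[1/S]$ has trivial class group. Choose cochains $z=z_{b,b^*}$, bilinear in $(b,b^*)$, with
$$dz=b\cup b^*.$$

Let $q$ be an auxiliary prime modulo which every $\ell\in S$ is a $p$th power. Let $\kappa_q:G_\Q\to\F_p$ be a character of conductor $q$. It is trivial on $G_\ell$ for $\ell\in S$. Since $H^*(G_q,W)=0$, there is a unique $w_q\in W$ with $b|_{G_q}=dw_q$. Then $z-w_q\cup b^*$ is an unramified cocycle on $G_q$ with values in $k(1)$. Define
$$\lambda_q(b,b^*)=\mathrm{inv}_q\bigl(\kappa_q\cup(z-w_q\cup b^*)\bigr)\in k.$$
This is bilinear. It is nonzero exactly when $z-w_q\cup b^*$ is nonzero at $\mathrm{Frob}_q$.

\begin{lemma}\label{obstruction}
Let $\kappa=\sum a_q\kappa_q$, where $a_q\in k$ and the sum is over primes of this kind in $Q$. If $b$ lifts to a Selmer class for $W\otimes(1+x\kappa)$, then $\sum a_q\lambda_q(b,b^*)=0$ for all $b^*$.
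\end{lemma}

\pf Write the lifted cocycle as $b+xy$. Then $dy=-\kappa\cup b$, so
$$\omega=y\cup b^*-\kappa\cup z$$
is a $2$-cocycle on $G_{\Q,S\cup Q}$ with values in $k(1)$. The sum of its local invariants is zero.

At $\ell\in S$ we have $\kappa=0$, and $y$ is a cocycle satisfying the local condition. The invariant is therefore zero.

At $q\in Q$, the cochain $y-\kappa\cup w_q$ is a cocycle, hence a coboundary. So $\omega$ is cohomologous to $-\kappa\cup(z-w_q\cup b^*)$. The cup product of two unramified classes vanishes. Hence the invariant is $-a_q\lambda_q(b,b^*)$ if $q$ occurs in $\kappa$, and is zero otherwise.\eop

\begin{lemma}\label{heisenberg}
If $b\neq0$ and $b^*\neq0$, there are infinitely many such primes $q$ of depth $n$ with $\lambda_q(b,b^*)\neq0$.
\end{lemma}

\pf Let $L$ be the compositum of $L_0(\mu_{p^n})$ and the field cut out by $\chi$. The centre of $SL_2(k_1)^2$ is a normal subgroup of order $4$ of $\mathrm{Gal}(L/\Q)$, and it has no invariants in $W$ or $W^*$. So $b$ and $b^*$ restrict to nonzero homomorphisms on $G_L$.

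The modules $W$ and $W^*$ are absolutely irreducible by (ii). They are not isomorphic, as their $t$-parts differ. Hence the pairs $(b(g),b^*(g))$, for $g\in G_L$, span $W\oplus W^*$.

For $g_1,g_2\in G_L$ we have $z(g_1g_2)=z(g_1)+z(g_2)-\langle b(g_1),b^*(g_2)\rangle$. On the commutator $\tau=[g_1,g_2]$ this gives
$$z(\tau)=\langle b(g_2),b^*(g_1)\rangle-\langle b(g_1),b^*(g_2)\rangle.$$
The right side is a nonzero alternating form on $W\oplus W^*$. We can therefore choose $g_1,g_2$ with $z(\tau)\neq0$.

The element $\tau$ acts trivially on $L(\ell^{1/p}:\ell\in S)$, and it is killed by $b$ and $b^*$. Replacing $\sigma_0$ by $\tau\sigma_0$ thus preserves all the conditions on $q$. It leaves $w_q$ and the value of $b^*$ unchanged, and it adds $z(\tau)$ to the value of $z$. So $z-w_q\cup b^*$ is nonzero at one of these two elements. Now apply Chebotarev's theorem.\eop

\noindent{\bf Proof of Theorem \ref{exist}.} For each $i$, and each pair of nonzero classes $b,b^*$, put into $Q$ one prime given by Lemma \ref{heisenberg}. The number of these primes does not depend on $n$.

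Fix $i$. Among the forms $\sum a_q\lambda_q$ on $\Sel(W)\times\Sel(W^*)$, choose one, $\lambda$, of largest rank $j_0$. Suppose that $j_0<j$. Then there are nonzero $b$ and $b^*$ in its left and right kernels. Choose $q$ with $\lambda_q(b,b^*)\neq0$. Some minor of size $j_0+1$ of $\lambda+a\lambda_q$ is then a polynomial in $a$ with nonzero linear term and degree at most $j$. Since $\#k>j$, it is nonzero for some $a\in k$, a contradiction.

So $\lambda$ has rank $j$, and by (\ref{euler}) its left kernel is a line. Let $\kappa$ be the corresponding combination of the $\kappa_q$. The deformation $\rb\otimes(1\pm x\kappa/2)$ is a point of $R_Q$. For the appropriate sign it has $W_{i,A}=W_i\otimes(1+x\kappa)$. Lemma \ref{obstruction} now gives condition 2), and continues to do so if $Q$ is enlarged.

Condition 1) is obtained as usual. We have $H^1(\mathrm{Gal}(L/K),\ad\rb(1))=0$. For the trace zero part this is because $H^1(SL_2(k_1),\mathrm{Ad}^0)=0$ when $p\geq7$, and for the scalars it is because $\overline\ve\neq1$. A nonzero dual Selmer class for $\ad\rb(1)$ is therefore nonzero on $G_L$. The span of its values contains the scalars or the trace zero matrices, and each of these has nonzero image in the coinvariants of $\sigma_0$. Multiplying $\sigma_0$ by an element of $G_L$, we find auxiliary primes at which the class is nonzero. A bounded number of them kills the dual Selmer group. Add further auxiliary primes to reach a fixed cardinality.

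By (iii), the ordinary condition at each $v|p$ has dimension $\dim H^0(G_v,\ad\rb)+1$. By (iv), the other primes above $S$ contribute nothing to Wiles' formula. Each of the $2\#Q$ primes above $Q$ contributes $2$, the complex place contributes $-4$, and the global invariants contribute $1$. The tangent space of $R_Q$ thus has dimension $2+4\#Q-4+1=4\#Q-1$.\eop

\section{Deformation rings}

We now prove Theorem \ref{main}. Choose nondegenerate auxiliary sets $Q_n$ of depth $n$ and cardinality $s$, and put $g=4s-1$. Set
$$R_\infty=\cO[[X_1,\dots,X_g]],\qquad\Lambda=\cO[[Z_0,\dots,Z_g]],\qquad\fa=(Z_0,\dots,Z_g).$$
Choose surjections $R_\infty\to R_{Q_n}$, and surjections $\Lambda\to\cO[\Delta_{Q_n}]$ taking the $1+Z_i$ to generators of the cyclic factors.

By Proposition \ref{gma}(3), the modules $B_1,B_2$, and hence the ideal $I$, have a bounded number of generators. So there is a fixed power series ring $D$ over $R_\infty$ with surjections $D\to\tT_{Q_n}$ that lift $R_\infty\to\tT_{Q_n}/I$ and take the new variables into $I$.

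Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. For $D$-modules $E_n$ with a bounded number of generators, put
$$E_\infty=\varprojlim_a\ \prod_{\mathcal U}E_n/\m_D^aE_n .$$
This construction is right exact and commutes with tensor products. If the $E_n$ are $\tT_{Q_n}$-modules with a bounded number of generators over $\Lambda$, we may use the powers of $\m_\Lambda$ instead of those of $\m_D$.

We obtain a $\Lambda$-algebra $\tT_\infty$ and finite $\tT_\infty$-modules $B_{1,\infty}$, $B_{2,\infty}$, $M_\infty$, $N_\infty$. Let $I_\infty$ be the image of $B_{1,\infty}\otimes B_{2,\infty}$ in $\tT_\infty$. Lemma \ref{square} and Propositions \ref{two} and \ref{gma} give the following.
\begin{itemize}
\item $R_\infty$ surjects onto $\tT_\infty/I_\infty$, and $I_\infty$ annihilates $N_\infty$.
\item $N_\infty$ is the cokernel of an endomorphism of $\Lambda^a$, and $N_\infty/\fa=N_\emptyset$.
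\item $M_\infty$ is finite free over $\Lambda$ and surjects onto $N_\infty\oplus N_\infty$.
\item $M_\infty/\fa$ is a $\tT_\emptyset$-module in which each characteristic zero eigensystem has multiplicity at most two.
\end{itemize}

\begin{lemma}\label{free}
We have $R_\infty=\tT_\infty/I_\infty$, and $N_\infty$ is free over this ring, of some rank $\mu\geq1$. Moreover $R_\infty/\fa=R$.
\end{lemma}

\pf This is the argument of [CG]. The module $N_\infty$ is nonzero, and its dimension is at most $\dim R_\infty=\dim\Lambda-1$. It is therefore $\Lambda$-torsion, so its square presentation is injective and it has depth $\dim\Lambda-1$. By the Auslander--Buchsbaum formula it is free over the regular ring $R_\infty$.

In particular $R_\infty$ acts faithfully. The surjections from $R_\infty$ to the patched ring of the $R_{Q_n}$, and from there to $\tT_\infty/I_\infty$, are thus isomorphisms. The last assertion follows because $R_{Q_n}/\fa=R$.\eop

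Thus $I_\infty$ is a prime ideal. Let $\mathcal V$ be the localisation of $\tT_\infty$ at $I_\infty$.

\begin{lemma}\label{dvr}
$\mathcal V$ is a discrete valuation ring, and $M_\infty\otimes\mathcal V$ is free over it.
\end{lemma}

\pf Fix $i$. There are only finitely many maps $R_\infty\to A=k[x]/(x^2)$. So one map $f$ satisfies Definition \ref{nondeg}(2) for $\mathcal U$-almost all $n$. By Lemma \ref{free}, it factors through $\tT_{Q_n}/I$ for almost all $n$.

By Proposition \ref{gma}(3), the image of $\Hom(B_i,A)\to\Hom(B_i,k)$ has dimension at most one. This says that $B_i\otimes_fA$ has at most one free summand. The same is then true of $B_{i,\infty}\otimes_fA$.

Since $R_\infty$ is a power series ring, $f$ lifts to a map $R_\infty\to k[[x]]$. The module $B_{i,\infty}\otimes k[[x]]$ has rank at most one. By semicontinuity, $B_{i,\infty}\otimes\mathrm{Frac}(R_\infty)$ has dimension at most one. By Nakayama's lemma, $B_{i,\infty}\otimes\mathcal V$ is cyclic. As this holds for both values of $i$, the maximal ideal $I_\infty\mathcal V$ is principal.

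The module $M_\infty\otimes\mathcal V$ is nonzero, since it surjects onto $N_\infty\otimes\mathcal V$. The prime $I_\infty$ contains the image of a nonzero element of $\Lambda$, because $N_\infty$ is $\Lambda$-torsion. That element is a nonzerodivisor on $M_\infty$. Hence $\mathcal V$ is not Artinian, so it is a discrete valuation ring, and $M_\infty\otimes\mathcal V$ is torsion free.\eop

\noindent{\bf Proof of Theorem \ref{main}.} Let $\mathfrak q\subset I_\infty$ be the kernel of $\tT_\infty\to\mathcal V$. The ring $\tT_\infty/\mathfrak q$ is finite over $\Lambda$ and contains $\Lambda$, because $\mathfrak q$ is a minimal prime in the support of the free module $M_\infty$. So there is a prime $\mathfrak x\supset\mathfrak q$ lying over $\fa$. The fibre of $M_\infty$ at $\mathfrak x$ is a characteristic zero fibre of $M_\infty/\fa$, and so has dimension at most two. By semicontinuity the fibre at $\mathfrak q$ also has dimension at most two.

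By Lemma \ref{dvr}, $M_\infty\otimes\mathcal V$ is therefore free of rank at most two. It surjects onto $(N_\infty\oplus N_\infty)\otimes\mathcal V$, which is a vector space of dimension $2\mu$ over the residue field of $\mathcal V$. Hence $\mu=1$, and
$$N_\emptyset=N_\infty/\fa\simeq R_\infty/\fa=R.$$
The ring $R$ acts through $\T_\m$. Every element of $\T_\m$ commutes with $R$, and so lies in $\mathrm{End}_R(N_\emptyset)=R$. This proves the theorem in the weights (\ref{weight}), and hence, by Section 2, in all weights.\eop

\section{Odds and ends}

\subsection{Constant coefficients}

\noindent{\bf Proof of Corollary \ref{constant}.} Since $\rb$ is irreducible, Poincar\'e duality identifies $H_1(Y_0(\n),\cO)_\m$ with $H^2(Y_0(\n),\cO)_\m$; we normalise the Hecke action on homology accordingly. For $v|p$ the Hecke polynomial has roots $T_v$ and $0$ modulo $\m$. By Lemma \ref{stab}, our module is therefore the ordinary cohomology at level $\n p$.

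The ratio $\overline\phi_{v,1}/\overline\phi_{v,2}$ is $\overline\ve$ times the unramified character with value $T_v^2/S_v\neq1$. So (iii) holds, and Theorem \ref{main} applies.

If $\m$ does not come from a cusp form, the homology is finite, and hence so is $R$. Then $R$ is unchanged when we pass to a sufficiently congruent weight satisfying (\ref{weight}). By Lemma \ref{free} it is the quotient of a regular ring of dimension $g+1$ by $g+1$ elements. It is therefore a complete intersection.\eop

\subsection{Torsion and lifting}

Let $\Sel(\ad\rb)$ be the tangent space of $R/\varpi$, that is, the adjoint Selmer group of $\rb$.

\begin{cor}
In the situation of Corollary \ref{constant}, $H_1(Y_0(\n),\cO)_\m$ is a cyclic $\cO$-module if and only if $\Sel(\ad\rb)=0$. In that case it is isomorphic to $\cO/\varpi^n$, where $n\leq\infty$ is maximal such that $\rb$ has a lift to $\cO/\varpi^n$ that is ordinary of weight $(0,1)$ and unramified outside $S$.
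\end{cor}

\pf The ring $R$ is a quotient of $\cO$ exactly when $R/\varpi$ has zero tangent space. In that case $R=\cO/\varpi^n$, with $n$ as stated, by the universal property.\eop

Freeness alone gives the implication from cyclicity to the vanishing of the Selmer group. The converse requires the rank to be one.

\section{References}

\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{2mm}

[ACC] Allen, P., Calegari, F., Caraiani, A., Gee, T., Helm, D., Le Hung, B., Newton, J., Scholze, P., Taylor, R., Thorne, J., {\it Potential automorphy over CM fields}, Ann. of Math. 197 (2023), 897--1113.

[BGGT] Barnet-Lamb, T., Gee, T., Geraghty, D., Taylor, R., {\it Potential automorphy and change of weight}, Ann. of Math. 179 (2014), 501--609.

[BC1] Bella\"{\i}che, J., Chenevier, G., {\it Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

[BC2] Bella\"{\i}che, J., Chenevier, G., {\it The sign of Galois representations attached to automorphic forms for unitary groups}, Compositio Math. 147 (2011), 1337--1352.

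[Be] Berger, T., {\it On the Bloch--Kato conjecture for the Asai $L$-function}, preprint, 2015.

[BW] Borel, A., Wallach, N., {\it Continuous cohomology, discrete subgroups, and representations of reductive groups}, second edition, AMS, 2000.

[CG] Calegari, F., Geraghty, D., {\it Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018), 297--433.

[CV] Calegari, F., Venkatesh, A., {\it A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019).

[CGH] Caraiani, A., Gulotta, D., Hsu, C.-Y., Johansson, C., Mocz, L., Reinecke, E., Shih, S.-C., {\it Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations}, Compositio Math. 156 (2020), 1152--1230.

[CN] Caraiani, A., Newton, J., {\it On the modularity of elliptic curves over imaginary quadratic fields}, arXiv:2301.10509.

[CS] Caraiani, A., Scholze, P., {\it On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024), 483--590.

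[DDT] Darmon, H., Diamond, F., Taylor, R., {\it Fermat's last theorem}, in Current Developments in Mathematics 1995, International Press.

[GN] Gee, T., Newton, J., {\it Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022), 395--458.

[Ge] Geraghty, D., {\it Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019), 1341--1427.

[KR] Khare, C., Ramakrishna, R., {\it Finiteness of Selmer groups and deformation rings}, Invent. Math. 154 (2003), 179--198.

[Ko] Koshikawa, T., {\it On the generic part of the cohomology of local and global Shimura varieties}, arXiv:2106.10602.

[MT] Mazur, B., Tate, J., {\it Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987), 711--750.

[Mok] Mok, C. P., {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015), no. 1108.

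[Mo] Morel, S., {\it On the cohomology of certain noncompact Shimura varieties}, Annals of Math. Studies 173, Princeton, 2010.

[P] Pink, R., {\it On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification}, Math. Ann. 292 (1992), 197--240.

[S] Scholze, P., {\it On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015), 945--1066.

[V] Vign\'eras, M.-F., {\it Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progress in Math. 137, Birkh\"auser, 1996.

[W] Wiles, A., {\it Modular elliptic curves and Fermat's last theorem}, Ann. of Math. 141 (1995), 443--551.

\endgroup

\end{document}
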